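# Quasilinear wave equations without localization: global existence and the sharp null condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence for quasilinear wave equations in two and three space dimensions when the data are small in an ordinary Sobolev space, with no weights and no angular regularity. In two dimensions we determine exactly which equations $g^{\alpha\beta}(\partial u)\partial_\alpha\partial_\beta u=0$ are stable under such data. Alinhac's two null conditions turn out to be insufficient. In three dimensions we obtain global existence and scattering for all symmetric single-speed cubic systems with derivative nonlinearities. We also show that the classical null condition is necessary and sufficient there for scalar variational equations.

## 1. Introduction

Let $n\in\{2,3\}$, $X=(t,x)\in\mathbb R^{1+n}$, $m=\operatorname{diag}(-1,1,\dots,1)$ and $\Box=m^{\alpha\beta}\partial_\alpha\partial_\beta$. Write $g(\xi,\xi')=g^{\alpha\beta}\xi_\alpha\xi'_\beta$. The null covectors are the multiples of $\ell_\omega=(1,-\omega)$, $\omega\in S^{n-1}$. For $U$ with values in $\mathbb R^D$ we consider

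$$g^{\alpha\beta}(\partial U)\partial_\alpha\partial_\beta U=f(\partial U),\qquad (U,\partial_tU)|_{t=0}=(U_0,U_1).\tag{1}$$

Here $g^{\alpha\beta}=g^{\beta\alpha}$ and $f$ are smooth, $g(0)=m$ and $f(P)=O(|P|^3)$. The $g^{\alpha\beta}$ are scalars unless stated otherwise. We put $h=g-m$ and denote the linear part of $g$ by $g_1$.

### Previous results

Small localized data give global solutions under the null condition when $n=3$ (Christodoulou [4], Klainerman [12]). The same holds under the quadratic and cubic null conditions when $n=2$ (Alinhac [1], for compactly supported data). Later work reduced the localization required.

- For $n=2$, Cai, Lei and Masmoudi [3] replaced compact support by weighted norms, for fully nonlinear equations and for $\Box v=A^\gamma\partial_\gamma\, m(\partial v,\partial v)$. Hou and Yin [8] treated general quasilinear null forms, again with weights. Uniform top-order bounds for localized data are proved in [5, 13].
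- For cubic systems with $n=3$, Gao, Li and Yin [6] proved global existence with a weight $\langle x\rangle^\mu$, $\mu>0$. Without a weight they obtained the lifespan $e^{c/\varepsilon^2}$ for derivative nonlinearities, and stated global existence as open.
- For quadratic null forms with $n=3$, Gao and Yin [7] treated the Chaplygin gas with weight $\langle x\rangle^{1+\mu}$. Zhang and Zhou [19] treated scalar null forms assuming slightly more than two angular derivatives.

Unweighted results are known for wave maps [17], which are semilinear. Ifrim and Tataru conjectured such results for cubic quasilinear dispersive flows. Their conjecture has been proved for Schrödinger flows [10] and for gravity waves [9]. To my knowledge, no unweighted global result was known for the quadratic and cubic quasilinear wave equations considered here, even for the relativistic membrane. Table 1 of [7] summarizes the known cases.

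### New results

We use two conditions.

**(Q)** There are vectors $A_i$ and a linear function $B$ such that
$$g_1(P)(\xi,\xi)=B(P)\,m(\xi,\xi)-2\sum_{i=1}^D(A_i\cdot\xi)\,m(P^i,\xi).$$

**(N)** For every null $\ell$, as $c\to0$ in $\mathbb R^D$,
$$g(\ell\otimes c)(\ell,\ell)=O(|c|^4),\qquad f(\ell\otimes c)=O(|c|^5).$$

Condition (Q) holds trivially when there are no quadratic terms. Condition (N) is the usual null condition on the quadratic, cubic and quartic terms. Throughout, $N\ge20$ is an integer. This threshold is not optimized.

**Theorem 1.** *Assume (Q), and if $n=2$ assume also (N). If*
$$\varepsilon=\|U_0\|_{L^\infty}+\|(\nabla U_0,U_1)\|_{H^N}$$
*is small enough, then (1) has a unique global solution, and*
$$\sup_{t\in\mathbb R}\|\partial U(t)\|_{H^N}\le C\varepsilon .$$
*For $n=3$ the same holds when the $g^{\alpha\beta}(P)=m^{\alpha\beta}\mathrm{Id}+O(|P|^2)$ are symmetric $D\times D$ matrices. Whenever $g_1=0$, there are free waves $U_\pm$ with $\|\partial(U-U_\pm)(t)\|_{H^s}\to0$ as $t\to\pm\infty$, for all $s<N$.*

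Call an equation *stable* if for every $\eta>0$ all sufficiently small data in $H^{N+1}\times H^N$ have a solution on $t\ge0$ with $\sup_t\|\partial U(t)\|_{H^N}\le\eta$.

**Theorem 2.** *Consider a scalar equation $g^{\alpha\beta}(\partial u)\partial_\alpha\partial_\beta u=0$.*

*(a) For $n=2$, it is stable if and only if (Q) and (N) hold.*

*(b) Suppose that $n=2$, (Q) holds and (N) fails, or that $n=3$ and $g_1(\ell)(\ell,\ell)\neq0$ for some null $\ell$. Then there are $C_c^\infty$ data, arbitrarily small in $H^{N+1}\times H^N$, with no global $C^2$ solution.*

For example, both of the two-dimensional equations
$$\Box u=(\partial_tu)^3\partial_t^2u,\qquad \Box u=\partial_1u\,\partial_2\partial_tu-\partial_2u\,\partial_1\partial_tu$$
satisfy Alinhac's conditions, and neither is stable.

**Corollary 3.**

*(a) The equations of [3] are globally solvable without weights. This holds for the quasilinear class with small data in $H^{N+1}\times H^N$, and for the fully nonlinear null form equations $\Box u=\mathcal F(\partial^2u,\partial^2u)$ on $\mathbb R^{1+2}$ with small data in $H^{N+2}\times H^{N+1}$.*

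*(b) For $n=2,3$, the equations of timelike minimal graphs of any codimension, and of Chaplygin potential flow, are stable.*

*(c) Let $L(p)=\frac12m(p,p)+L_3(p)+L_4(p)+\cdots$ be the Taylor expansion of a scalar Lagrangian. For $n=3$, its Euler–Lagrange equation is stable if and only if $L_3$ vanishes on the light cone. For $n=2$, it is stable if and only if $L_3$, $L_4$ and $L_5$ do.*

We do not decide the case of quadratic null forms violating (Q) when $n=3$. We also do not treat multiple speeds or coefficients depending on $U$ itself, both of which [6] allows.

### Method

Sobolev data have no uniform decay rate. In three dimensions even the $L^2_tL^\infty_x$ estimate fails [15]. We replace decay by three translation-invariant tools.

1. A Strichartz estimate for weights with bounded flux through light cones (§3). It places cubic null forms in $L^1_tL^2_x$ when $n=2$.
2. Estimates for waves along arbitrary causal curves (§4).
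3. A ghost weight in the spirit of [1], defined as the value function of an optimal control problem (§5).

## 2. Preliminaries

Put $T_\omega w=\nabla w+\omega\,\partial_tw$, so that $|T_\omega w|=|\partial w-\ell_\omega\partial_tw|$.

A constant multilinear form $\mathcal N$ on covectors is *null* if $\mathcal N(\ell,\dots,\ell)=0$ for all null $\ell$. We allow a 2-tensor to occupy two slots. Under (N), the Taylor terms of $h$ of degree 2 and 3, and those of $f$ of degree 3 and 4, are sums of null forms in the components $P^i$. This follows by polarizing in $c$.

**Lemma 4.** *If $\mathcal N$ is null and $k\ge2$, then $\mathcal N(\partial w_1,\dots,\partial w_{k-1},\partial^2w_k)$ is a finite sum of terms $\mathcal N'(\partial w_1,\dots,\partial w_{k-1},\partial\partial_\gamma w_k)$ with $\mathcal N'$ null.*

*Proof.* The polynomial $\mathcal N(\xi,\dots,\xi)$ is divisible by $m(\xi,\xi)$. Also, $\mathcal N$ differs from its symmetrization by a sum of forms that are each antisymmetric in two slots. So $\mathcal N$ is a sum of products in which two slots enter through $m$ or an antisymmetric form, and the others through coordinates.

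The claim is clear unless these two slots are the last two. In that case an antisymmetric form gives zero, and for $m$ we use
$$\Box w_k\,\partial_\alpha w_1=\big(\partial_\gamma\partial^\gamma w_k\,\partial_\alpha w_1-\partial_\alpha\partial^\gamma w_k\,\partial_\gamma w_1\big)+m(\partial\partial_\alpha w_k,\partial w_1).\qquad\square$$

For functions on an interval, $\|\cdot\|_{V^p}$ denotes the $p$-variation seminorm. Let $[r]_p$ be the $p$-variation of a primitive of $r$. Set
$$[r]=[r]_{3/2},\qquad \|\chi\|_W=\sup|\chi|+\|\chi\|_{V^{3/2}}.$$
Then $|\int r|\le[r]_p\le\|r\|_{L^1}$, and $[r]$ is subadditive when the interval is split. Hölder's inequality and Young's theorem on Stieltjes integrals [18] give, for continuous $\chi$,

$$[r]\le\|r\|_{L^1}^{1/3}[r]_2^{2/3},\qquad [\chi r]\lesssim\|\chi\|_W[r].\tag{2}$$

We use the classical local existence theory freely. We also use the standard Strichartz estimates for a free wave $w$ with frequency $|\xi|\approx\lambda$:

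$$\|\partial w\|_{L^4L^\infty}\lesssim\lambda^{3/4}\|\partial w(0)\|_2\quad(n=2),\qquad \|\partial w\|_{L^3L^6}\lesssim\lambda^{2/3}\|\partial w(0)\|_2\quad(n=3).\tag{3}$$

## 3. A Strichartz estimate for weights of bounded flux

**Proposition 5.** *Let $\rho\ge0$ on $\mathbb R^{1+2}$ satisfy $\int\rho(t_0\pm|x-x_0|,x)\,dx\le\Gamma$ for all $(t_0,x_0)$ and both signs. Then every free wave with frequency $\approx\lambda$ satisfies*
$$\|\partial w\|_{L^2_tL^4_x(\rho\,dx)}\lesssim\lambda^{1/2}\Gamma^{1/4}\|\partial w(0)\|_2 .$$

*Proof.* This is an endpoint estimate of the kind studied by Keel and Tao [11]. By scaling we may take $\lambda=\Gamma=1$.

Put $d\mu=\rho\,dx\,dt$ and $k(t,x)=\langle|t|-|x|\rangle^{-2}$. By stationary phase, the frequency-localized half-wave kernels are $O(|t|^{-1/2}k)$. Foliating by time translates of cones gives

$$\sup_X\int k(X-X')\,d\mu(X')\lesssim1.\tag{4}$$

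By the $TT^*$ argument it suffices to bound
$$\iint|t-t'|^{-1/2}k(X-X')H(X)H(X')\,d\mu(X)\,d\mu(X')$$
for $H\ge0$ of norm one in $L^2_tL^{4/3}_x(\rho\,dx)$. Write $H=a(t)r(X)^{3/4}$ with $\|a\|_2=1$ and $\int r\rho\,dx\le1$ for each $t$.

In the region $|t-t'|\ge\max(r(X),r(X'))$, the integrand is at most
$$k(X-X')\,(ar^{1/2})(X)\,(ar^{1/2})(X').$$
By (4) and Schur's test, this region contributes $\lesssim\int a^2r\,d\mu\le1$.

By symmetry it remains to treat $|t-t'|\le r(X)$. For fixed $X$, Hölder's inequality bounds the $X'$ integral by
$$\Big(\int k^4d\mu\Big)^{1/4}\Big(\int_{|t-t'|\le r(X)}|t-t'|^{-2/3}a(t')^{4/3}dt'\Big)^{3/4}\lesssim r(X)^{1/4}\big(\mathcal M(a^{4/3})(t)\big)^{3/4},$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. This region therefore contributes
$$\lesssim\int a\,\big(\mathcal M(a^{4/3})\big)^{3/4}dt\lesssim1,$$
because $\mathcal M$ is bounded on $L^{3/2}$. $\square$

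## 4. Waves along causal curves

Let $Y(s)$ be a piecewise $C^1$ curve on a compact interval. Assume that $\frac12\le\dot Y^0\le2$ and that $Y$ is causal, meaning $\ell_\omega\cdot\dot Y\ge0$ for all $\omega$. When $n=2$, let $S(s)$ be a complex 2-tensor such that

$$\big|S-\tfrac12\dot Y^0\,\ell_\omega\otimes\ell_\omega\big|^2\le C_0\,\ell_\omega\cdot\dot Y\qquad\text{for all }\omega.\tag{5}$$

Let $b$ be real and continuous with $\|b\|_W\le2$, and put $X(s)=Y(s)-b(s)e_0$. Assume that $X^0$ is increasing and takes values in $[0,T]$. For real $w$ put
$$\|w\|_Z=\|\partial w(0)\|_{H^6}+\|\Box w\|_{L^1([0,T];H^6)}.$$

**Proposition 6.** *The following estimates hold uniformly in the curve and in $T$.*

*(a) If $n=3$, then $\int|\partial w(X(s))|^2ds\lesssim\|w\|_Z^2$.*

*(b) If $n=2$, $k\in\{2,3\}$ and $\mathcal N$ is null, then*
$$\big[\mathcal N(\partial w_1(X),\dots,\partial w_k(X),S)\big]\lesssim\prod_i\|w_i\|_Z.$$

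*Proof.* In (a) we bound $[\partial w_1\cdot\partial w_2]$, which suffices. In Steps 1–4 we take $b=0$ and free waves, and prove the bounds with the norms $\|\partial w_i(0)\|_{H^3}$.

**Step 1: cutting the curve.** Reparametrize so that $Y=(t,x(t))$, and replace $S$ by $S/\dot Y^0$. Continue the curve to the future with $\dot x=0$ and $S=0$. The functions $z_\omega(t)=t-\omega\cdot x(t)$ are nondecreasing.

Cut the parameter range into consecutive intervals $I=[t',t'']$ with
$$t''-t'-|x(t'')-x(t')|=1.$$
Then $z_\omega(I)$ has length at least 1 for every $\omega$, with equality for some $\omega_I$. On $I$ put
$$\delta=\dot z_{\omega_I}^{1/2},\qquad\theta=|\omega-\omega_I|.$$
Thus $\|\delta\|_{L^2(I)}=1$ and $S=\frac12\ell_{\omega_I}\otimes\ell_{\omega_I}+O(\delta)$.

The quantity $\sqrt{2\dot z_\omega}$ is the distance from $(\dot x,\sqrt{1-|\dot x|^2})$ to $(\omega,0)$. The triangle inequality therefore gives

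$$\big|\sqrt{2\dot z_\omega}-\theta\big|\le\sqrt2\,\delta,\qquad \theta^2=2\dot z_\omega+O(\theta\delta+\delta^2).\tag{6}$$

**Step 2: plane waves.** As in [17], we decompose into plane waves. If $w$ has frequency $\approx\lambda$, polar coordinates and Plancherel's theorem give
$$\partial w=\int_{S^{n-1}}\ell_\omega F(t-\omega\cdot x,\omega)\,d\omega,\qquad \|F\|_{L^2}\approx\lambda^{\frac{n-1}2}\|\partial w(0)\|_2 .$$
Here $F(\cdot,\omega)$ is real and has frequency $\approx\lambda$. Put $G=\partial_z^{-1}F$ and define
$$c(I,\omega)=\|F(\cdot,\omega)\|_{H^1(z_\omega(I))},\qquad c'(I,\omega)=\|G(\cdot,\omega)\|_{V^2(z_\omega(I))},\qquad d=c^{1/3}(c+c')^{2/3}.$$
Note that $d\ge c$.

For fixed $\omega$ the intervals $z_\omega(I)$ do not overlap, and $|G(z'')-G(z')|^2\le4\int_{z'}^{z''}|GF|$. Hence, in $\ell^2_IL^2_\omega$, we have $\|c\|\lesssim\langle\lambda\rangle\|F\|_2$ and $\|c'\|\lesssim\lambda^{-1/2}\|F\|_2$. By Hölder's inequality,

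$$\|d\|_{\ell^2_IL^2_\omega}\lesssim(\lambda+\lambda^{-1/3})\,\lambda^{\frac{n-1}2}\|\partial w(0)\|_2.\tag{7}$$

The right side is summable over the dyadic pieces of a wave with $\partial w(0)\in H^3$. So it suffices to treat frequency-localized waves, with bounds in terms of (7) and (3).

Write $\varphi(t)=F(z_\omega(t),\omega)$. Since $|z_\omega(I)|\ge1$, Sobolev's inequality and (6) give

$$\|\varphi\|_{L^\infty(I)}+\|(\theta+\delta)\varphi\|_{L^2(I)}\lesssim c.\tag{8}$$

**Step 3: two plane waves.** Consider two profiles $\varphi_1,\varphi_2$ on $I$ with $\theta_1\ge\theta_2>0$. By (8),
$$\|\varphi_1\varphi_2\|_{L^1}\lesssim\theta_1^{-1}\theta_2^{-1}c_1c_2.$$
By (6),
$$\theta_1^2\varphi_1\varphi_2=2\varphi_2\frac{d}{dt}G_1(z_{\omega_1})+O\big((\theta_1\delta+\delta^2)|\varphi_1\varphi_2|\big).$$
By (8), the error has $L^1$ norm $\lesssim c_1c_2$.

For the main term, split $I$ into intervals $I_j$ such that $z_{\omega_2}(I_j)$ has length between 1 and 2. For any interval $I'\subset I$, integration by parts gives
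$$\Big|\int_{I'\cap I_j}\varphi_2\,dG_1\Big|\lesssim\|F_2\|_{H^1(z_{\omega_2}(I_j))}\ \operatorname*{osc}_{I'\cap I_j}G_1(z_{\omega_1}).$$
Summing in $j$ by Cauchy–Schwarz, we get $|\int_{I'}\varphi_2\,dG_1|\lesssim c_2\|G_1\|_{V^2(z_{\omega_1}(I'))}$. Square-summing over disjoint intervals $I'$ gives
$$[\varphi_1\varphi_2]_2\lesssim\theta_1^{-2}(c_1+c_1')c_2.$$
By (2), on $I$,

$$[\varphi_1\varphi_2]\lesssim\theta_1^{-2}(\theta_1/\theta_2)^{1/3}d_1d_2.\tag{9}$$

**Step 4: summation.** Let $n=k=2$. Since $\mathcal N$ is null, $\mathcal N(\ell_{\omega_1},\ell_{\omega_2},S)$ equals a constant of size $O(\theta_1)$ plus $O(\delta)$ on $I$. By (8), $\|\delta\varphi_1\varphi_2\|_{L^1}\lesssim\theta_1^{-1}c_1c_2$. Combining this with (9), we see that both here and in case (a) a pair of directions contributes at most
$$C\,\theta_1^{1-n}(\theta_1/\theta_2)^{1/3}d_1d_2 .$$
The case $\theta_2\ge\theta_1$ is symmetric.

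The set $\{\theta\approx2^{-j}\}$ has measure $\lesssim2^{-j(n-1)}$. So the dyadic blocks of this kernel have norm $\lesssim(\theta_2/\theta_1)^{\frac{n-1}2-\frac13}$ on $L^2(S^{n-1})$. The exponent is positive, so the kernel is bounded by Schur's test. Summing over $I$ by Cauchy–Schwarz and using (7) proves both bilinear estimates.

Now let $n=2$ and $k=3$. On $I$, nullity gives
$$|\mathcal N(\partial w_1,\partial w_2,\partial w_3,S)|\lesssim\sum_i\big(|T_{\omega_I}w_i|+\delta|\partial w_i|\big)\prod_{j\ne i}|\partial w_j|.$$
By (8), the factor in parentheses has $L^2(I)$ norm $\lesssim\|c_i(I,\cdot)\|_{L^2_\omega}$. So it lies in $L^2$ along the whole curve. The other two factors lie in $L^4$ by (3). This gives an $L^1$ bound.

**Step 5: the shift.** Let $r(s,\beta)$ be the expression to be estimated, with the free waves evaluated at $Y(s)-\beta e_0$. Time translates and time derivatives of free waves are free. Hence
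$$\sup_\beta\,[\partial_\beta^jr(\cdot,\beta)]\lesssim R:=\prod_i\|\partial w_i(0)\|_{H^6},\qquad j\le3 .$$
Multiply by a cutoff in $\beta$ that equals 1 on $[-2,2]$ and is supported in $(-\pi,\pi)$, and expand in a Fourier series. This gives
$$r(s,b(s))=\sum_{l\in\mathbb Z}r_l(s)e^{\mathrm ilb(s)},\qquad [r_l]\lesssim\langle l\rangle^{-3}R.$$
Since $\|e^{\mathrm ilb}\|_W\lesssim\langle l\rangle$, (2) gives $[r(\cdot,b)]\lesssim R$.

**Step 6: general $w$.** By Duhamel's formula, $\partial w$ is a superposition of terms $1_{t\ge\tau}\partial w^{(\tau)}$, where the $w^{(\tau)}$ are free and have total norm $\lesssim\|w\|_Z$. Since $X^0$ is increasing, these cutoffs only restrict $s$ to a subinterval. Minkowski's inequality completes the proof. $\square$

## 5. Proof of Theorem 1 when $g_1=0$

By approximation we may assume $\partial U(0)\in H^\infty$. For a solution on $[0,T]$, with $a$ ranging over space-time multi-indices, put
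$$\mathcal E=\sum_{|a|\le N}\|\partial\partial^aU\|_{L^\infty L^2},\qquad \mathcal D=\sum_{|a|\le N-4}\|\Box\partial^aU\|_{L^1L^2},\qquad\eta=\mathcal E+\mathcal D.$$
For small $\eta$ we will prove, uniformly in $T$,

$$\mathcal D\lesssim\eta^3,\qquad \mathcal E^2\lesssim\varepsilon^2+\eta^4.\tag{10}$$

At $T=0$ the equation gives $\eta\lesssim\varepsilon$. A continuity argument then yields global existence with $\eta\lesssim\varepsilon$. Negative times are treated by reflection. Since $\Box U\in L^1H^{N-4}$, the solution scatters in $H^{N-4}$, and hence in $H^s$ for all $s<N$ by interpolation.

### 5.1. The bound for $\mathcal D$

Let $w$ range over the components of $\partial^aU$ with $|a|\le N-4$. Let $\mathbf w$ be the collection of all these $w$ and their first spatial derivatives. Put
$$\Psi=|\partial\mathbf w|,\qquad \rho(X)=\min_{\omega}|T_\omega\mathbf w(X)|^2,$$
with $\rho=0$ for $t\notin[0,T]$. Note that $\Psi\lesssim\eta$. The dyadic pieces of $w$ satisfy
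$$\|\partial w_\lambda\|_{L^\infty L^2}\lesssim\eta\langle\lambda\rangle^{-4},\qquad\|\Box w_\lambda\|_{L^1L^2}\lesssim\eta .$$

At a point of a light cone with conormal $\ell_\omega$, the energy flux density of $w_\lambda$ is $\frac12|T_\omega w_\lambda|^2$. By the energy identity, its total flux is $\lesssim\eta^2\langle\lambda\rangle^{-4}$. The flux of $\nabla w_\lambda$ is likewise $\lesssim\eta^2\lambda^2\langle\lambda\rangle^{-4}$. Summing the square roots bounds the flux of $\nabla w$, and the energy identity bounds the flux of $w$ directly.

On every cone, $\rho$ is at most twice the flux density of $\mathbf w$. So for $n=2$, Proposition 5 applies to $\rho$ with $\Gamma\lesssim\eta^2$.

We now subdivide time, as in [2]. Split $[0,T]$ into $O(\langle\lambda\rangle^4)$ intervals, on each of which $\|\Box w_\lambda\|_{L^1L^2}\le\eta\langle\lambda\rangle^{-4}$. On each interval apply Duhamel's formula together with (3) or Proposition 5. The time exponents are at least 2, so adding the intervals costs a factor $O(\langle\lambda\rangle^2)$. The dyadic sum $\sum_\lambda\langle\lambda\rangle\lambda^\kappa\langle\lambda\rangle^{-2}$ converges for $0<\kappa<1$. Therefore

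$$\|\Psi\|_{L^4L^\infty}\lesssim\eta,\quad\|\Psi\|_{L^2L^4(\rho)}\lesssim\eta^{3/2}\quad(n=2),\qquad\quad\|\Psi\|_{L^3L^6}\lesssim\eta\quad(n=3).\tag{11}$$

For every $\omega$ we have
$$\partial^2w=-(\omega\cdot\nabla\partial_tw)\,\ell_\omega\otimes\ell_\omega+O(|T_\omega\nabla w|+|\Box w|).$$
To see this, work modulo $O(|T_\omega\nabla w|)$. Then $\partial_i\partial_jw=-\omega_i\partial_j\partial_tw$, and symmetry in $i,j$ makes $\nabla\partial_tw$ parallel to $\omega$. Finally, $\partial_t^2w=\Delta w-\Box w$.

Differentiate the equation $\Box U=f-h^{\alpha\beta}\partial_\alpha\partial_\beta U$. When $n=2$, apply (N) at each point with the minimizing $\omega$. After absorbing the terms $\Psi^2|\Box w|$, we get
$$\sum_w|\Box w|\lesssim\rho^{1/2}\Psi^2+\Psi^5\quad(n=2),\qquad \sum_w|\Box w|\lesssim\Psi^3\quad(n=3).$$
Since $\|\rho^{1/2}\Psi^2\|_{L^1L^2}=\|\Psi\|_{L^2L^4(\rho)}^2$, (11) gives $\mathcal D\lesssim\eta^3$.

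### 5.2. The energy current and its paths

Let $v$ take values in $\mathbb C$ if $n=2$, and in $\mathbb R^D$ if $n=3$. Let $\langle\cdot,\cdot\rangle$ be the real inner product. Define
$$J^\alpha(X,\zeta)=-2\langle g^{\alpha\beta}\zeta_\beta,\zeta_0\rangle+\delta^\alpha_0\langle g^{\mu\nu}\zeta_\mu,\zeta_\nu\rangle,\qquad J_v=J(X,\partial v),$$
where $g=g(\partial U(X))$. Then $J^0=(1+O(|h|))|\zeta|^2$ and

$$\operatorname{div}J_v=-2\big\langle g^{\alpha\beta}\partial_\alpha\partial_\beta v+(\partial_\alpha h^{\alpha\beta})\partial_\beta v,\ \partial_tv\big\rangle+\big\langle(\partial_th^{\mu\nu})\partial_\mu v,\partial_\nu v\big\rangle.\tag{12}$$

A *path* is a solution of $\dot X=J(X,\zeta(s))$ in the slab $0\le t\le T$, where $\zeta$ is piecewise constant and $|\zeta|=1$.

Call a component $w$ of $\partial^aU$ *low* if $|a|\le N-10$. Low components satisfy $\|w\|_Z\lesssim\eta$. Put $\Phi^2=\sum_{w\text{ low}}|\partial w|^2$, so that $\Phi\le\Psi$.

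**Lemma 7.** *Along every path the following hold.*

*(a) If $n=3$, then $\int\Phi^2ds\lesssim\eta^2$.*

*(b) If $n=2$, then $\int\Phi^4ds\lesssim\eta^4$. Moreover, $[\mathcal N(\partial w_1,\dots,\partial w_k,\zeta,\bar\zeta)]\lesssim\eta^k$ for $k=2,3$, low $w_i$ and null $\mathcal N$.*

*Proof.* The bound for $\int\Phi^4ds$ follows from (11). A path need not be causal for $m$, so we shift it. Put $Y=X+be_0$, with $b=0$ at the start.

If $n=3$, then $\ell_\omega\cdot J\ge-C|h|$. Taking $\dot b=C|h|\lesssim\Phi^2$ makes $Y$ causal.

If $n=2$, put $\zeta'=\zeta-\zeta_0\ell_\omega$. A direct computation gives
$$\ell_\omega\cdot J=|\zeta'|^2-h(\zeta,\bar\zeta)+2\operatorname{Re}h(\zeta',\bar\zeta).$$
Take $\dot b=h(\zeta,\bar\zeta)+C|h|^2$ with $C$ large. Then
$$\ell_\omega\cdot\dot Y\ge\tfrac12|\zeta'|^2+|h|^2\qquad\text{for all }\omega.$$
Also $\dot Y^0=1+O(|h|)$, and $\zeta\otimes\bar\zeta=\frac12\ell_\omega\otimes\ell_\omega+O(|\zeta'|)$ because $|\zeta|=1$. So (5) holds with $S=\zeta\otimes\bar\zeta$. By (N), $\dot b$ is a sum of null forms as in (b), plus $O(\Phi^4)$.

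In both cases, consider an initial segment of the path on which $\|b\|_W\le2$. Proposition 6 applies there and gives $\|b\|_W\le2[\dot b]\lesssim\eta^2$. This norm depends continuously on the endpoint of the segment. Hence $\|b\|_W\le2$ on the whole path, and Proposition 6 proves the lemma. $\square$

### 5.3. The ghost weight

For a function $\chi$ on the slab, put $\|\chi\|_{\mathcal W}=\sup_{\text{paths}}\|\chi\circ X\|_W$.

**Lemma 8.** *Let $r(X,\zeta)$ be a real quadratic form in $\zeta$ with bounded Lipschitz coefficients. Suppose that $[r]\le1$ along every path. Then there is a Lipschitz function $q$ with $\|q\|_{\mathcal W}\le5$ such that*
$$J(X,\zeta)\cdot\partial q\ge r(X,\zeta)\qquad\text{for almost every }X\text{ and all }\zeta.$$
*Consequently, for $\partial v\in C^\infty([0,T];H^\infty)$,*

$$\iint r(X,\partial v)\le C\|\partial v\|_{L^\infty L^2}^2-\iint q\operatorname{div}J_v.\tag{13}$$

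*Proof.* Let $q(X)$ be the supremum of $\int r\,ds$ over all paths from $\{t=0\}$ to $X$. Then $|q|\le1$.

Parametrize paths by $t$. For each fixed control $\zeta(t)$ on $[0,T]$, Gronwall's inequality shows that the integral is a Lipschitz function of the endpoint. The Lipschitz constant does not depend on the control, so $q$ is Lipschitz. This constant may depend on $T$, but it enters no estimate.

By concatenating paths, we see that $q(X(s))-\int^sr$ is nondecreasing along every path. Its total increase is at most 3, so $\|q\circ X\|_{V^{3/2}}\le4$.

At a point where $q$ is differentiable, apply this monotonicity to a constant control. This gives the pointwise inequality for $|\zeta|=1$, and homogeneity gives it for all $\zeta$. Integration by parts yields (13). $\square$

### 5.4. The bound for $\mathcal E$

Let $|a|\le N$. Let $v=\partial^aU$ if $n=3$, and let $v$ be a component of $\partial^aU$ if $n=2$. We claim that for bounded Lipschitz $\chi$,

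$$\Big|\iint\chi\operatorname{div}J_v\Big|\lesssim\eta^4\|\chi\|_{\mathcal W}.\tag{14}$$

We have
$$g^{\alpha\beta}\partial_\alpha\partial_\beta\partial^aU=\partial^af-[\partial^a,h^{\alpha\beta}]\partial_\alpha\partial_\beta U.$$
Each term on the right is a smooth function of $\partial U$ times a product of factors $\partial\partial^{a_i}U$, with $|a_i|\le N$ and $\sum|a_i|\le N+1$. Since $N\ge20$, at most one factor is not low.

**The case $n=3$.** Put $e=\sum_{|a|\le N}|\partial\partial^aU|^2$. By (12), $|\operatorname{div}J_v|\lesssim\Phi^2e$. By Lemma 7, Lemma 8 applies to $r=(C\eta^2)^{-1}\Phi^2|\zeta|^2$. Summing (13) over $a$ gives
$$\iint\Phi^2e\lesssim\eta^2\Big(\mathcal E^2+\iint\Phi^2e\Big).$$
Hence $\|\operatorname{div}J_v\|_{L^1}\lesssim\eta^4$, which implies (14).

**The case $n=2$.** Here we must use cancellation. Let $v^1,v^2,\dots$ list the components of all $\partial^aU$ with $|a|\le N$. For bounded Lipschitz complex 2-tensor fields $\Pi$, define
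$$\|\Pi\|_*=\sup_{\text{paths}}\,[\Pi(\zeta,\bar\zeta)],\qquad \Lambda=\max_{i,j}\ \sup_{\|\Pi\|_*\le1}\Big|\iint\Pi(\partial v^i,\partial v^j)\Big|.$$
By (2), $\|\chi\Pi\|_*\lesssim\|\chi\|_{\mathcal W}\|\Pi\|_*$.

Let $v$ be a linear combination of the $v^i$ with complex coefficients of size $O(1)$. Then

$$\operatorname{div}J_v=\sum_{i,j}\Pi_{ij}(\partial v^i,\partial v^j),\qquad\|\Pi_{ij}\|_*\lesssim\eta^2.\tag{15}$$

To prove (15), Taylor expand $h$ and $f$ in (12). By (N) and Lemma 4, the terms coming from the cubic and quartic parts of the equation have the form
$$\mathcal N(\partial w_1,\dots,\partial w_k,\partial v^i,\partial v^j),$$
where $k\in\{2,3\}$, $\mathcal N$ is null and the $w_l$ are low. All other terms have coefficients $O(\Phi^4)$. Lemma 7 now gives (15).

It follows that

$$\Big|\iint\chi\operatorname{div}J_v\Big|\lesssim\eta^2\Lambda\|\chi\|_{\mathcal W}.\tag{16}$$

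Given $\Pi$ with $\|\Pi\|_*\le1$, apply (13) to $r=\operatorname{Re}\big(e^{\mathrm i\alpha}\Pi(\zeta,\bar\zeta)\big)$ with a suitable real $\alpha$. This bounds $|\iint\Pi(\partial v,\partial\bar v)|$. Polarizing with $v=v^i+\mathrm i^lv^j$, $0\le l\le3$, then bounds $\Lambda$.

Since $\operatorname{div}J_v\in L^1$ on the finite slab, this shows first that $\Lambda<\infty$. Using (16) with $\chi=q$, it then gives $\Lambda\lesssim\mathcal E^2+\eta^2\Lambda$. So $\Lambda\lesssim\eta^2$, and (16) becomes (14).

**Conclusion.** Let $\psi(x)$ satisfy $|\nabla\psi|\le\frac12$. Take $\chi=\chi_0((\psi(x)-t)/\nu)$, where $\chi_0$ is a smooth nondecreasing step from 0 to 1. Since $J^0-J^j\partial_j\psi\gtrsim|\zeta|^2$, the function $\chi$ is monotone along paths. Thus $\|\chi\|_{\mathcal W}\le2$.

Integrate $\operatorname{div}(\chi J_v)$ over the slab, use (14), and let $\nu\to0$. We obtain

$$\sum_{|a|\le N}\int_{\{0<\psi<T\}}|\partial\partial^aU|^2(\psi(x),x)\,dx\lesssim\varepsilon^2+\eta^4.\tag{17}$$

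Taking $\psi$ constant gives the second bound in (10). This proves Theorem 1 when $g_1=0$. $\square$

## 6. Removing the quadratic terms

Under (Q), the quadratic terms can be removed exactly by shearing the graph of $U$:
$$\tilde X=X+\sum_iA_iU^i(X),\qquad\tilde U(\tilde X)=U(X).$$
Put $P=\partial U$, $\tilde P=\tilde\partial\tilde U$ and $E\xi=\xi+\sum_i(A_i\cdot\xi)P^i$. The chain rule gives
$$\sum_j(\delta_{ij}-A_j\cdot\tilde P^i)P^j=\tilde P^i,\qquad \sum_j(\delta_{ij}-A_j\cdot\tilde P^i)\,\partial^2U^j=E\,(\tilde\partial^2\tilde U^i)\,E^{T}.$$
So for small gradients, (1) is equivalent to an equation of the same form, with
$$\tilde g(\tilde P)(\xi,\xi)=\frac{g(P)(E\xi,E\xi)}{1+B(P)},\qquad \tilde f^i(\tilde P)=\frac{\sum_j(\delta_{ij}-A_j\cdot\tilde P^i)f^j(P)}{1+B(P)}.$$
By (Q), $\tilde g_1=0$. If $\tilde P=\ell\otimes\tilde c$, then $P=\ell\otimes c$ with $|c|\approx|\tilde c|$, and $E\ell$ is parallel to $\ell$. Hence (N) is preserved.

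It remains to transfer the estimates. Solve (1) for $|t|\le1$. There $|U|+|\partial U|\lesssim\varepsilon$. The local energy identity bounds the left side of (17) by $C\varepsilon^2$ on every graph of slope at most $\frac12$ in this slab. The set $\{\tilde t=0\}$ is such a graph.

By the chain rule, at corresponding points,

$$\sum_{|a|\le N}|\tilde\partial\tilde\partial^a\tilde U|\approx\sum_{|a|\le N}|\partial\partial^aU|.\tag{18}$$

Indeed, in each product all factors but one are bounded by Sobolev's inequality. So $\tilde U$ has data of size $O(\varepsilon)$.

By §5, $\tilde U$ extends to all of $\mathbb R^{1+n}$. By (17) in both time directions, its energy on every graph of slope at most $\frac12$ is $O(\varepsilon^2)$.

The map $\tilde X\mapsto\tilde X-\sum A_i\tilde U^i(\tilde X)$ has derivative $\mathrm{Id}+O(\varepsilon)$, so it is a global diffeomorphism. It therefore defines a global solution $U$ with the given data. Each slice $\{t=\text{const}\}$ is a graph of slope $O(\varepsilon)$ in the $\tilde X$ variables. Now (18) gives $\|\partial U(t)\|_{H^N}\lesssim\varepsilon$. This completes the proof of Theorem 1. $\square$

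## 7. Proof of Theorem 2

Sufficiency in (a) is Theorem 1. For the remaining claims we localize exact plane waves. Combining one-dimensional solutions with a domain of dependence argument is an idea used by Lindblad [14].

### 7.1. Localized simple waves

After a rotation, a given null direction is $\ell=\ell_{e_1}$. Write $x=(x_1,x')$ and $z=t-x_1$. Suppose that
$$g(\sigma\ell)(\ell,\ell)=2\gamma\sigma^k+O(\sigma^{k+1}),$$
where $k\ge1$ and $\gamma$ may vanish.

Define $p(\sigma)=(p_0(\sigma),-\sigma,0)$ by the ordinary differential equation
$$g(p)(p',p')=0,\qquad p_0(0)=0,\quad p_0'(0)=1.$$
Expanding this equation gives $c:=p_0'=1+\gamma\sigma^k+O(\sigma^{k+1})$.

Fix a nonzero $\varphi\in C_c^\infty(-3,3)$. For small $a>0$, solve
$$\sigma_t+c(\sigma)\sigma_{x_1}=0,\qquad\sigma|_{t=0}=a\varphi'(-x_1).$$
Then $\partial\sigma$ is parallel to $p'(\sigma)$. So $p(\sigma)=\partial\bar u$ for an exact solution $\bar u$ with $\bar u|_{t=0}=a\varphi(-x_1)$. While $\bar u$ is smooth, $\partial\bar u$ is $O(a)$ and is supported in $|z|\le3$.

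**Lemma 9.** *Assume that $k\le2$, or that $k=3$ and (Q) holds. Put $\vartheta=a^{k/2}$ and fix $K\ge1$. For small $a$ there are $C_c^\infty$ data of size $O_K(a^{1-k(n-1)/4})$ in $H^{N+1}\times H^N$ with the following property. Any $C^2$ solution with these data agrees with $\bar u$ in*
$$\{0\le t\le K\vartheta^{-2},\ |z|\le3,\ |x'|\le K\vartheta^{-1}\}$$
*for as long as both solutions exist.*

*Proof.* At $\partial\bar u$ we have $h=O(a)$ and $h(\ell,\ell)=O(\vartheta^2)$. We also have $h(\ell,e_j)=O(\vartheta)$ for $j\ge2$. For $k=3$ this last bound uses (Q), which gives $g_1(\ell)(\ell,e_j)=0$.

Hence for $\xi=(1+\beta,-\omega)$ with $0\le\beta\le1$ and $|\omega-e_1|\le\vartheta$,
$$g(\partial\bar u)(\xi,\xi)\le-\beta+C_1\vartheta^2.$$
Take $\beta=2C_1\vartheta^2$, $L=4+2C_1K$ and $R=K'\vartheta^{-2}$, with $K'$ large in terms of $K$ and $L$. Let
$$\Omega=\{0\le t\le K\vartheta^{-2},\ |x-Re_1|\le R+L-(1+\beta)t\}.$$
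For $|z|\le3$, the second condition reads
$$z+\beta t+\frac{|x'|^2}{|x-Re_1|+R-x_1}\le L .$$
The denominator is at least $R$, and it is at most $4R$ in $\Omega$. So within $|z|\le3$ and the given time range, $\Omega$ contains $\{|x'|^2\le R\}$ and is contained in $\{|x'|^2\le8LR\}$.

The lateral boundary of $\Omega$ has conormal $\xi$ with $\omega=(Re_1-x)/|Re_1-x|$. Where $|z|\le3$, we have $|\omega-e_1|\le C(L/R)^{1/2}\le\vartheta$. Elsewhere $g(\partial\bar u)=m$. Thus the lateral boundary is spacelike for $g(\partial\bar u)$.

Multiply the data of $\bar u$ by a cutoff in $x'$ at scale $\sqrt{8LR}$, leaving them unchanged on $\Omega\cap\{t=0\}$. The new data have the stated size. If $u$ is a solution with these data, then $u-\bar u$ solves a linear homogeneous equation with principal part $g(\partial\bar u)$. The energy estimate gives $u=\bar u$ in $\Omega$. $\square$

### 7.2. Shocks

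If $\gamma\ne0$, the characteristics of $\sigma$ cross at a time comparable to $a^{-k}=\vartheta^{-2}$. As that time is approached, $\partial_1^2\bar u$ becomes unbounded in $|z|\le3$.

The data in Lemma 9 tend to zero with $a$ when $k(n-1)<4$. Taking $K$ large proves (b). It also proves instability for $n=2$ whenever the quadratic or the cubic null condition fails.

### 7.3. Failure of (Q)

One case remains: $n=2$, $g(\sigma\ell)(\ell,\ell)=O(\sigma^3)$ for all null $\ell$, and (Q) fails.

**A bad direction.** Parametrize null directions by $\ell(s)=(1+s^2,1-s^2,2s)$. Then

$$m(\ell(s),\ell(r))=-2(s-r)^2.\tag{19}$$

The polynomial $g_1(\ell(s))(\ell(r),\ell(r))$ has degree at most 2 in $s$ and at most 4 in $r$. It vanishes for $s=r$.

Suppose it vanished to second order on $s=r$. By (19), it would equal $-2m(\ell(s),\ell(r))\,A\cdot\ell(r)$ for some $A$. Null covectors span, and a quadratic form vanishing on the cone is a multiple of $m$. So (Q) would follow.

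Hence, after a rotation,
$$\kappa:=2g_1(\ell)(\ell,e_2)\ne0\qquad\text{for }\ell=\ell_{e_1}.$$
Differentiating the null condition along the cone gives $g_1(e_2)(\ell,\ell)=-\kappa$.

**The linearized operator.** Choose $\varphi$ with $\kappa\varphi'(z)=-z$ on $[-2,2]$. Fix a large $M$, and apply Lemma 9 with $k=2$ and $K=2M$. The resulting data have size $O_M(a^{1/2})$.

Use the coordinates $\tau=a^2t$, $y=ax_2$ and $z$. In these coordinates
$$\partial=\ell\,\partial_z+ae_2\,\partial_y+a^2e_0\,\partial_\tau .$$
Since $c=1+O(\sigma^3)$, the wave $\bar u$ is smooth for $0\le\tau\le K$, and $\sigma/a\to\varphi'(z)$ in $C^\infty$ as $a\to0$. Moreover, $\partial\bar u=\sigma\ell+O(a^4)$ and $\partial^2\bar u=\sigma_z\,\ell\otimes\ell+O(a^4)$.

Let $\mathcal L$ be the linearization of the equation at $\bar u$. Substituting these expansions, we find that the coefficients of $a^{-2}\mathcal L$ converge in $C^\infty$ to those of
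$$\mathcal L_0=-2\partial_\tau\partial_z+\partial_y^2+\kappa\varphi'\partial_z\partial_y-\kappa\varphi''\partial_y .$$
This is a linearization of Pavlov's equation [16]. For $|z|\le2$ it reads
$$\mathcal L_0=-2\partial_\tau\partial_z+\partial_y^2-z\partial_z\partial_y+\partial_y.$$

**A ray with growing frequency.** The phase $\phi=y+\log|z|$ solves the eikonal equation of $\mathcal L_0$. The transport equation for the amplitude $b$ is
$$\Big(\partial_\tau-\frac z2\partial_y+\frac{z^2}2\partial_z\Big)b=\frac z2\,b .$$
Follow the ray
$$z=-(1+\tau/2)^{-1},\qquad y=\log(1+\tau/2)$$
up to $\tau_*=2(M-1)$. It stays inside the region of Lemma 9. Along it, $|\phi_z|$ grows from 1 to $M$. The amplitude is proportional to $|z|$, and the Jacobian of the ray flow is proportional to $z^2$.

Since $\phi_z\neq0$, the eikonal equation of $\mathcal L$ can be solved for $\phi_\tau$ when $a$ is small. By smooth dependence of characteristics, the phase and the transport equation for $\mathcal L$ are small perturbations of those above near the ray.

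Choose $b(0)$ with small support around the start of the ray, and put $t_*=a^{-2}\tau_*$. In the original coordinates, on the support of $b$, we have $|\partial\phi(0)|\lesssim1$ and $|\partial_1\phi(t_*)|\ge M/2$. Also
$$\|b(t_*)\|_2\gtrsim M^{-2}\|b(0)\|_2 .$$
The constants here do not depend on $M$ or $a$.

**Norm inflation.** Suppose the equation is stable. Fix a small $\eta$, and let $\varepsilon$ be the corresponding size of data. Given $M$, fix $a$ so small that the localized data have norm at most $\varepsilon/2$. Let $u$ be their global solution. It equals $\bar u$ near the ray. From now on $\mathcal L$ denotes the linearization at $u$.

Normalize $\|b(0)\|_2=c_0\varepsilon$, with $c_0$ small and depending only on $N$. Put
$$v_\lambda=\lambda^{-N-1}b\cos(\lambda\phi).$$
On $[0,t_*]$ we have $\|\mathcal Lv_\lambda\|_2=O(\lambda^{-N-1})$ as $\lambda\to\infty$. For large $\lambda$ the data of $u+v_\lambda$ have norm at most $\varepsilon$. Let $u+d_\lambda$ be their solution. By stability, $\|\partial d_\lambda\|_{H^N}\le2\eta$.

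On $[0,t_*]$, the energy estimate for differences gives $\|\partial d_\lambda\|_2=O(\lambda^{-N})$. By interpolation and the equation, $\|\partial d_\lambda\|_\infty+\|\partial^2d_\lambda\|_\infty\to0$. Since
$$|\mathcal Ld_\lambda|\lesssim|\partial d_\lambda|\big(|\partial d_\lambda|+|\partial^2d_\lambda|\big),$$
we get $\|\mathcal L(d_\lambda-v_\lambda)\|_2=o(\lambda^{-N})$. The linear energy estimate then gives $\|\partial(d_\lambda-v_\lambda)\|_2=o(\lambda^{-N})$.

At time $t_*$ we have $\|\partial_1v_\lambda\|_2\gtrsim\varepsilon M^{-1}\lambda^{-N}$. By nonstationary phase, the part of $\partial_1v_\lambda$ with frequency $|\xi_1|\le\lambda M/4$ is $O(\lambda^{-\infty})$ in $L^2$. Therefore, for large $\lambda$,
$$2\eta\ge\|\partial d_\lambda(t_*)\|_{H^N}\gtrsim\varepsilon M^{N-1}.$$
This is false for large $M$. Theorem 2 is proved. $\square$

## 8. Proof of Corollary 3

**(a)** The quasilinear equations of [3] have
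$$g(p)(\xi,\xi)=m(\xi,\xi)-2(A\cdot\xi)m(p,\xi),$$
which satisfies (Q) and (N).

In the fully nonlinear case we may take the bilinear form $\mathcal F$ symmetric. The polynomial $\mathcal F(\ell(s)^{\otimes2},\ell(r)^{\otimes2})$ is then symmetric in $s,r$ and vanishes for $s=r$. So it is divisible by $(s-r)^2$. By (19), it equals $m(\ell(s),\ell(r))\,\beta(\ell(s),\ell(r))$ for a symmetric bilinear form $\beta$.

The tensors $\ell\otimes\ell$ span the trace-free symmetric tensors. Hence there is a constant tensor $C$ with
$$\mathcal F(\partial^2u,\partial^2u)=\beta^{\mu\nu}m(\partial\partial_\mu u,\partial\partial_\nu u)+(C^{\mu\nu}\partial_\mu\partial_\nu u)\,\Box u .$$
Solve the equation for $\Box u$ and differentiate. Put $U=\partial u$, $P_\mu=\partial U_\mu$ and $\Theta=(1-C^{\mu\nu}\partial_\mu U_\nu)^{-1}$. We obtain (1) with $f=0$ and
$$g(P)(\xi,\xi)=m(\xi,\xi)-2\Theta\,\beta^{\mu\nu}\xi_\nu\, m(P_\mu,\xi)-\Theta^2\beta^{\mu\nu}m(P_\mu,P_\nu)\,C(\xi,\xi).$$
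This satisfies (Q) and (N). Theorem 1 bounds $\|\partial^2u(t)\|_{H^N}$ uniformly, so the local solution $u$ continues for all time.

**(b)** Minimal graphs solve (1) with $f=0$ and $g=(m+\sum_iP^i\otimes P^i)^{-1}$. Here $g_1=0$ and $g(\ell\otimes c)(\ell,\ell)=0$.

For Chaplygin potential flow, write $p=(p_0,\mathbf p)$ and $\xi=(\xi_0,\boldsymbol\xi)$. Then
$$g(p)(\xi,\xi)=-(\xi_0+\mathbf p\cdot\boldsymbol\xi)^2+(1+2p_0+|\mathbf p|^2)|\boldsymbol\xi|^2 .$$
So $g_1(p)(\xi,\xi)=2p_0\,m(\xi,\xi)-2\xi_0\,m(p,\xi)$ and $g(\sigma\ell)(\ell,\ell)=0$. In both examples (Q) and (N) hold.

**(c)** Here $g=L''$, so $g(\sigma\ell)(\ell,\ell)=\frac{d^2}{d\sigma^2}L(\sigma\ell)$. Thus (N) says exactly that $L_3$, $L_4$ and $L_5$ vanish on the cone.

If $L_3$ vanishes on the cone, then $L_3=(A\cdot p)\,m(p,p)$ for some $A$. Hence
$$g_1(p)(\xi,\xi)=2(A\cdot p)m(\xi,\xi)+4(A\cdot\xi)m(p,\xi),$$
which is (Q). Theorems 1 and 2 now give both equivalences. $\square$
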